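\documentclass[11pt]{amsart}

\usepackage{amsfonts, amstext, amsmath, amsthm, amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\bdy}{{\partial}}
\newcommand{\abs}[1]{{\left\vert #1 \right\vert}}
\newcommand{\Gs}{{\mathbb{G}_{\sigma}}}
\newcommand{\Mt}{{\widetilde{M}}}
\newcommand{\calP}{{\mathcal{P}}}
\DeclareMathOperator{\Span}{span}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Finite filling detection for pairs of essential surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two essential surfaces in the exterior of a knot $K \subset Y$ determine a number $\delta$, computed from their slopes and Euler characteristics. For the checkerboard surfaces of an alternating diagram, $\delta$ is the Euler characteristic of the projection sphere. For surfaces with any number of sheets, in any closed orientable $3$--manifold $Y$, we prove the sharp inequality $\delta \leq 2/k$, where $k$ is the order of $K$ in $\pi_1(Y)$. If $\delta > 1/k$, then $\pi_1(Y)$ is finite, and if $\delta \geq 3/2$, then $Y$ is the $3$--sphere.

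The case $Y = S^3$ extends an inequality of Ichihara and Mizushima from Montesinos knots to all knots, and constrains the surfaces predicted by the colored Jones polynomial.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Since the time of Tait, alternating knots have been studied through their two checkerboard surfaces. Suppose a reduced alternating diagram has $c$ crossings, $b$ black regions and $w$ white regions. Then the checkerboard surfaces have Euler characteristics $b-c$ and $w-c$, and their boundary slopes differ by $2c$. Half the difference in slope, added to the two Euler characteristics, gives $b + w - c = 2$. Thus these three numbers remember that the diagram was drawn on a sphere. Howie \cite{howie} showed that any two spanning surfaces whose numbers add up to $2$ in this way force a knot to be alternating. Greene \cite{greene} found a closely related characterization using definite surfaces.

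Checkerboard surfaces, and more generally the state surfaces of a diagram, meet a meridian only once. However, the surfaces that come from character varieties, and those predicted by the colored Jones polynomial, may run along the knot many times. Two such surfaces do not fit together into a projection surface, and there is no visible Euler characteristic to compute.

The goal of this paper is to show that the same sum is still bounded, and still carries information about the ambient manifold. We begin with some definitions.

Let $K$ be a knot in a closed, connected, orientable $3$--manifold $Y$. We always assume that the exterior $M$ of $K$ is irreducible. Let $\mu \subset \bdy M$ be the meridian, and fix a longitude $\lambda$. A properly embedded, orientable surface $F \subset M$ is called \emph{essential} if every component has non-empty boundary, is $\pi_1$--injective, and is not boundary parallel. A one-sided surface is called essential if the frontier of its regular neighborhood is essential.

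Suppose the curves of $\bdy F$ are parallel to $p\mu + q \lambda$, where $q \neq 0$. We then say that $F$ is \emph{non-meridional}. Its \emph{slope}, \emph{number of sheets}, and \emph{complexity} are
$$ s(F) = \frac{p}{q}, \qquad m(F) = \abs{q} \cdot \abs{\bdy F}, \qquad x(F) = \frac{-\chi(F)}{m(F)}. $$
Passing from a one-sided surface to the frontier of its neighborhood changes neither $s$ nor $x$. For two non-meridional surfaces, define
$$ \delta(F_1, F_2) = \frac{\abs{s(F_1) - s(F_2)}}{2} - x(F_1) - x(F_2). $$
This number does not depend on $\lambda$. Our main result bounds $\delta$ in terms of the homotopy class of $K$. Throughout, we set $1/\infty = 0$.

\begin{theorem}\label{thm:order}
Let $K \subset Y$ be a knot with irreducible exterior, and let $k \leq \infty$ be the order of $K$ in $\pi_1(Y)$. Then any two non-meridional essential surfaces in the exterior of $K$ satisfy
$$ \delta(F_1, F_2) \leq \frac{2}{k}. $$
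\end{theorem}

In particular, $\delta \leq 0$ whenever $Y$ is aspherical and $K$ is not null-homotopic. The bound is attained for every finite $k$; see Remark \ref{rem:sharp}. When $\delta$ exceeds half of this bound, the two surfaces control the whole fundamental group of $Y$.

\begin{theorem}\label{thm:finite}
In the setting of Theorem \ref{thm:order}, suppose that $\delta(F_1, F_2) > 1/k$. Then $\pi_1(Y)$ is finite. If $F_1$ and $F_2$ are orientable, then
$$ \delta(F_1, F_2) \leq \frac{\theta}{k} + \frac{2 - \theta}{\abs{\pi_1(Y)}}, \qquad \text{where} \quad \theta = \Big(1 - \frac{1}{m(F_1)}\Big)\Big(1 - \frac{1}{m(F_2)}\Big). $$
In particular, if $\delta(F_1,F_2) > 1$ then $\pi_1(Y)$ is finite, and if $\delta(F_1,F_2) \geq 3/2$ then $Y \cong S^3$.
\end{theorem}

One may also fix $M$ and let $\mu$ vary. From this point of view, Theorem \ref{thm:finite} certifies that a Dehn filling is finite, using only the boundary curves and Euler characteristics of two surfaces.

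Differences of boundary slopes have been estimated by many authors, mostly for knots in $S^3$. Torisu \cite{torisu} gave a bound by the product of the genera of the two surfaces. For hyperbolic knots in $S^3$, Agol's bound on slope lengths \cite{agol} leads to $\abs{s(F_1) - s(F_2)} \leq 6(x(F_1) + x(F_2))$. Ichihara \cite{ichihara} compares boundary slopes with the degeneracy slopes of essential laminations. The closest results to ours are those of Ichihara and Mizushima \cite{im}, who proved $\delta \leq 2$ for Montesinos knots, and of Howie and Greene \cite{howie, greene}, whose arguments give $\delta \leq 2$ for spanning surfaces. The case $k = 1$ of Theorem \ref{thm:order} removes both restrictions.

This applies in particular to state surfaces. A Kauffman state $\sigma$ determines a spanning surface $S_\sigma$, whose spine is the state graph $\Gs$. If $\sigma$ is homogeneous and adequate, Ozawa \cite{ozawa} showed that $S_\sigma$ is essential, and Futer \cite{futer} showed that the reduced state graph detects whether $S_\sigma$ is a fiber. We find that the state graph also constrains every other essential surface.

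\begin{corollary}\label{cor:sphere}
Any two non-meridional essential surfaces in the exterior of a knot $K \subset S^3$ satisfy
$$ \abs{s(F_1) - s(F_2)} \leq 2 \big( x(F_1) + x(F_2) \big) + 4. $$
In particular, if $\sigma$ is a homogeneous, adequate state of a diagram of $K$, then every non-meridional essential surface $F$ satisfies $\abs{s(F) - s(S_\sigma)} \leq 2x(F) - 2\chi(\Gs) + 4$.
\end{corollary}

The quantity $\delta$ is also related to the colored Jones polynomial, which we normalize as in \cite{kt}. For large $n$ in a suitable arithmetic progression, the highest and lowest degrees of $J_K(n)$ have the form
$$ a n^2 + b n + O(1) \qquad \text{and} \qquad a^* n^2 + b^* n + O(1). $$
Garoufalidis \cite{garoufalidis} conjectured that $4a$ and $4a^*$ are boundary slopes. Kalfagianni and Tran \cite{kt} conjectured further that the corresponding surfaces can be chosen with complexities $-2b$ and $2b^*$. For adequate knots, the all--$A$ and all--$B$ state surfaces have these properties \cite{fkp:slopes, kt}. The following is immediate from Corollary \ref{cor:sphere}.

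\begin{corollary}\label{cor:jones}
Suppose the exterior of $K \subset S^3$ contains essential surfaces $F$ and $F^*$, of slopes $4a$ and $4a^*$, such that $x(F) \leq -2b$ and $x(F^*) \leq 2b^*$. Then
$$ (a - a^*) + (b - b^*) \leq 1. $$
\end{corollary}

Alternating knots attain equality, and Kalfagianni \cite{kalfagianni} has proposed that the degree span of $J_K(n)$ characterizes them. That problem motivated this work, and we do not settle it. Two steps are missing: we do not remove the hypothesis of Corollary \ref{cor:jones}, and we do not prove that $\delta = 2$ forces $K$ to be alternating when the surfaces have several sheets.

Our proof computes the dimension of one vector space in two ways. In a large finite cover of $M$, we label the components of the two surfaces by generic vectors. We then consider tensor-valued functions on the complementary regions, which may jump across a surface only in the direction of its label. An Euler characteristic count, combined with L\"uck approximation \cite{luck}, produces many such functions. On the other hand, such a function is determined by very few of its values. The second step rests on the fact that an arc of intersection looks like its own mirror image at its other end, which is also the source of the parity rule of Culler, Gordon, Luecke and Shalen \cite{cgls}. The use of generic directions is modeled on parallel redrawings in rigidity theory \cite{whiteley}. The overall count is similar in spirit to Friedman's sheaves on graphs \cite{friedman}, applied to a Guirardel core \cite{guirardel}. None of these theories is needed below.

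\section{Proof}\label{sec:proof}

We first dispose of some special cases. One-sided surfaces may be replaced by the frontiers of their neighborhoods, so we assume that $F_1$ and $F_2$ are orientable. Write $m_j = m(F_j)$ and $\delta = \delta(F_1,F_2)$.

If $M$ is a solid torus, then each $F_j$ is a union of meridian disks of $M$. Each disk has $k = \abs{\pi_1(Y)}$ sheets, so $\delta = 2/k$ and both theorems hold. Otherwise, $\bdy M$ is incompressible and $x(F_j) \geq 0$. If the two slopes agree, then $\delta \leq 0$ and there is nothing to prove.

From now on, we assume that $\bdy M$ is incompressible and that the slopes of $\bdy F_1$, $\bdy F_2$ and $\mu$ are distinct. Note that $M$ is aspherical, hence $\pi_1(M)$ is torsion-free. Give $\bdy M$ a flat metric, and isotope the surfaces so that their boundaries are geodesic and they meet transversely. By the usual innermost disk argument, we may assume that no circle of $F_1 \cap F_2$ bounds a disk in either surface. Fix a co-orientation of each $F_j$.

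The two boundaries meet in $m_1 m_2 \abs{s(F_1) - s(F_2)}$ points. Thus, if $i$ denotes the number of arcs in $F_1 \cap F_2$, we have
\begin{equation}\label{eq:delta}
m_1 m_2 \, \delta = i + m_2 \, \chi(F_1) + m_1 \, \chi(F_2).
\end{equation}

The intersection $F_1 \cap F_2$ cuts each $F_j$ into \emph{faces}. The union $F_1 \cup F_2$ cuts $M$ into \emph{regions}, and cuts $\bdy M$ into \emph{squares}. A neighborhood of an arc of $F_1 \cap F_2$ is cut into four \emph{quadrants}. We use the same words in every cover of $M$.

In the plane that covers a boundary torus, draw the lifts of $\bdy F_1$ horizontally and the lifts of $\bdy F_2$ vertically. The squares are then indexed by pairs $(u,v) \in \ZZ^2$. We always direct the axes so that $\mu$ acts as the translation by $\pm(m_2, m_1)$. This leaves us free to move the origin, and to reverse both axes at once. At every vertex of this grid, the line in the direction of $\mu$ passes through two opposite quadrants, which we call \emph{meridional}.

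\begin{lemma}\label{lemma:ends}
Let $\gamma$ be an arc of intersection, in $M$ or in a cover of $M$. Then each of the four quadrants around $\gamma$ is meridional at exactly one end of $\gamma$.
\end{lemma}

\begin{proof}
Give $\bdy M$ the boundary orientation. At a point of $\bdy F_1 \cap \bdy F_2$, rotate the line $\bdy F_1$ counterclockwise until it reaches $\bdy F_2$. This sweeps out two opposite quadrants. Since all three directions are parallel on $\bdy M$, either the swept quadrants are meridional at every point of $\bdy F_1 \cap \bdy F_2$, or they are meridional at no such point.

The boundary orientations at the two ends of $\gamma$ induce opposite orientations on the normal bundle of $\gamma$. Hence the quadrants swept out at one end are precisely those not swept out at the other end.
\end{proof}

Next, we choose the covers in which to work. We use the following results.
\begin{itemize}
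\item Fundamental groups of compact $3$--manifolds are residually finite. This is due to Hempel \cite{hempel}, given geometrization; see \cite{afw}.
\item If $S \subset M$ is a connected, two-sided, properly embedded, $\pi_1$--injective surface, then $\pi_1(S)$ is separable in $\pi_1(M)$. This is due to Przytycki and Wise \cite{pw}.
\item For any nested sequence of finite-index normal subgroups of $\pi_1(M)$ with trivial intersection, the first Betti numbers of the corresponding covers, divided by their degrees, tend to $0$. Indeed, L\"uck \cite{luck} showed that the limit is the first $L^2$--Betti number of $M$, which vanishes by a theorem of Lott and L\"uck \cite{lottluck}.
\end{itemize}

Fix a finite quotient $Q$ of $\pi_1(Y)$, and let $M_Q \to M$ be the regular cover with deck group $Q$. Since $\mu$ is trivial in $\pi_1(Y)$, it lifts to closed curves in $M_Q$. Thus, on a boundary torus of $M_Q$, the indices $(u,v)$ and $(u + m_2, v + m_1)$ name the same square. If $K$ has order $k_Q$ in $Q$, then $M_Q$ has $\abs{Q}/k_Q$ boundary tori.

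\begin{lemma}\label{lemma:cover}
For every $\varepsilon > 0$, there is a finite regular cover $M' \to M$, of some degree $d$, that factors through $M_Q$ and has the following properties. Here, $F'_j$ denotes the preimage of $F_j$.
\begin{enumerate}
\item\label{i:distinct} In the plane covering any torus of $\bdy M'$, any $m_2$ consecutive vertical lines belong to distinct components of $F'_2$. Likewise, any $m_1$ consecutive horizontal lines belong to distinct components of $F'_1$.
\item\label{i:betti} $b_1(M') \leq \varepsilon d$.
\item\label{i:region} If $R$ is a region of $M$ such that $\pi_1(R)$ has non-trivial image in $\pi_1(M)$, then at most $\varepsilon d$ regions of $M'$ lie over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be one of the two surfaces, and let $P$ be a boundary plane of the universal cover $\Mt$. We claim that distinct lines of $P$ lying over $\bdy F$ belong to distinct lifts of components of $F$. If not, some path in a lift of $F$ joins two of these lines. Its projection to $F$ is homotopic rel endpoints into $\bdy M$, but is not homotopic within $F$ into $\bdy F$. The double of this path is then a non-trivial loop in the double of $F$, which is trivial in the double of $M$. But an essential surface in $M$ is both incompressible and boundary incompressible, so its double is $\pi_1$--injective. This proves the claim.

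Consider pairs of distinct lines in a boundary plane of $\Mt$ that lie among $m(F)$ consecutive lifts of $\bdy F$. There are finitely many such pairs, up to the action of $\pi_1(M)$. By the claim, each pair lies on two distinct lifts $\widetilde{S}$ and $\widetilde{S}'$. If these cover different components of $F$, they remain distinct in every cover. Otherwise, $\widetilde{S}' = h \widetilde{S}$ for some $h$ outside the stabilizer $H$ of $\widetilde{S}$. Since $H$ is separable, there is a finite-index normal subgroup $N$ with $h \notin NH$. No element of $N$ takes $\widetilde{S}$ to $\widetilde{S}'$, and by normality the same holds for all translates of this pair.

Intersect these finitely many subgroups, for both surfaces, with $\pi_1(M_Q)$. Every finite-index normal subgroup of $\pi_1(M)$ contained in this intersection satisfies \eqref{i:distinct}. Choose a nested sequence of such subgroups with trivial intersection. Then \eqref{i:betti} holds far enough along the sequence. So does \eqref{i:region}: a non-trivial subgroup of $\pi_1(M)$ is infinite, so the order of its image in the deck groups tends to infinity.
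\end{proof}

Fix a cover $M'$ as in Lemma \ref{lemma:cover}, and set
$$ A = \RR^{m_2}, \qquad B = \RR^{m_1}. $$
Label each component of $F'_2$ by a vector $a \in A$, in such a way that any $m_2$ or fewer distinct components have linearly independent labels. For instance, one may use distinct points on the moment curve. In the same way, label each component of $F'_1$ by a vector $b \in B$. Every face inherits the label of its component, and every curve of $F'_1 \cap F'_2$ inherits two labels $a$ and $b$.

A \emph{potential} is a quadruple $(f,p,q,G)$ of the following kind.
\begin{enumerate}
\item[(P1)] $f$ assigns a real number to each arc of $F'_1 \cap F'_2$, and assigns $0$ to each circle.
\item[(P2)] $p$ assigns a vector of $A$ to each face of $F'_1$. When we cross a curve $\gamma \subset F'_1 \cap F'_2$ in the positive normal direction of $F'_2$, the value of $p$ increases by $f(\gamma) \, a$.
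\item[(P3)] $q$ assigns a vector of $B$ to each face of $F'_2$. When we cross $\gamma$ in the positive normal direction of $F'_1$, the value of $q$ increases by $f(\gamma) \, b$.
\item[(P4)] $G$ assigns a tensor in $A \otimes B$ to each region of $M'$. It increases by $p \otimes b$ when we cross a face of $F'_1$ positively, and by $a \otimes q$ when we cross a face of $F'_2$ positively.
\end{enumerate}
The potentials form a vector space $\calP$. The next lemma is the first half of our count.

\begin{lemma}\label{lemma:many}
We have $\dim \calP \geq m_1 m_2 \, d \, (\delta - \varepsilon)$. Furthermore, if $G$ vanishes on every region that meets $\bdy M'$, then $(f,p,q,G) = 0$.
\end{lemma}

\begin{proof}
The functions $f$ as in (P1) form a space of dimension $d i$. Given $f$, the co-oriented arcs weighted by $f(\gamma) \, a$ define a class in $H^1(F'_1; A)$, depending linearly on $f$. A function $p$ satisfying (P2) exists if and only if this class vanishes. In that case, $p$ is unique up to adding an element of $H^0(F'_1; A)$. The same applies to $q$. Since $F'_1$ and $F'_2$ have no closed components, the triples $(f,p,q)$ satisfying (P1)--(P3) form a space of dimension at least
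$$ d i + m_2 \, \chi(F'_1) + m_1 \, \chi(F'_2) = m_1 m_2 \, d \, \delta, $$
where the equality comes from \eqref{eq:delta}.

Given such a triple and a path in general position, add up the increments prescribed by (P4), with signs. Around a small loop linking a curve $\gamma$ of $F'_1 \cap F'_2$, the sum is
$$ \pm \big( (f(\gamma) \, a) \otimes b - a \otimes (f(\gamma) \, b) \big) = 0. $$
Thus the sum is invariant under homotopy rel endpoints, and defines a class in $H^1(M'; A \otimes B)$. This class depends linearly on the triple, and vanishes exactly when a function $G$ exists. By Lemma \ref{lemma:cover}\eqref{i:betti}, its vanishing imposes at most $m_1 m_2 \, \varepsilon d$ linear conditions. This proves the inequality.

Now, suppose $G$ vanishes on all regions that meet $\bdy M'$. Since labels are non-zero, $p$ and $q$ vanish on all faces that meet $\bdy M'$. The faces next to an arc are of this kind, so $f = 0$. Therefore $p$ and $q$ are constant on each component of their surfaces. Every component meets $\bdy M'$, hence $p = q = 0$. It follows that $G$ is constant, and so $G = 0$.
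\end{proof}

For the second half of the count, fix a potential. We call a region of $M_Q$ \emph{null} if $G$ vanishes on every region of $M'$ lying over it. A square or quadrant of $M_Q$ is null if it belongs to a null region.

Let $T$ be a boundary torus of $M_Q$. Every lift to $M'$ of the plane covering $T$ turns $G$ into a function $G(u,v)$ on $\ZZ^2$. A square $(u,v)$ of $T$ is null precisely when $G(u,v) = 0$ for all of these lifts. Given a lift, let $a_u$ be the label of the vertical line between columns $u-1$ and $u$, and let $b_v$ be the label of the horizontal line between rows $v-1$ and $v$. By (P4),
\begin{equation}\label{eq:jumps}
G(u,v) - G(u-1,v) \in a_u \otimes B, \qquad G(u,v) - G(u,v-1) \in A \otimes b_v.
\end{equation}
By Lemma \ref{lemma:cover}\eqref{i:distinct}, any $m_2$ consecutive vectors $a_u$ form a basis of $A$, and any $m_1$ consecutive vectors $b_v$ form a basis of $B$.

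The following lemma is the key step of the proof.

\begin{lemma}\label{lemma:corner}
If three of the quadrants around an arc of intersection in $M_Q$ are null, then so is the fourth.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:ends}, the fourth quadrant is meridional at one end of the arc. At that end, choose coordinates so that the fourth quadrant meets the square $(1,1)$, while the other three meet $(0,0)$, $(1,0)$ and $(0,1)$. These three squares are null. The square $(m_2, m_1)$ is also null, since it coincides with $(0,0)$ in $M_Q$.

Consider any lift of the plane to $M'$. Comparing $G(1,1)$ with $G(0,1) = 0$ and with $G(1,0) = 0$, we get
$$ G(1,1) \in (a_1 \otimes B) \cap (A \otimes b_1). $$
Thus $G(1,1) = t \, a_1 \otimes b_1$ for some $t \in \RR$. Next, walk from $(1,1)$ to $(m_2, m_1)$ along a monotone path of squares. Since $G(m_2,m_1) = 0$, equation \eqref{eq:jumps} gives
$$ t \, a_1 \otimes b_1 \in \Span(a_2, \ldots, a_{m_2}) \otimes B \; + \; A \otimes \Span(b_2, \ldots, b_{m_1}). $$
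The tensors $a_u \otimes b_v$, with $1 \leq u \leq m_2$ and $1 \leq v \leq m_1$, form a basis of $A \otimes B$. The right-hand side is spanned by the basis vectors other than $a_1 \otimes b_1$. Hence $t = 0$.
\end{proof}

\begin{lemma}\label{lemma:torus}
Let $T$ be a boundary torus of $M_Q$. If the squares $(0,0)$ and $(m_2, 0)$ of $T$ are null, then every square of $T$ is null.
\end{lemma}

\begin{proof}
In any lift of the plane, equation \eqref{eq:jumps} gives
$$ 0 = G(m_2,0) - G(0,0) = \sum_{u=1}^{m_2} a_u \otimes y_u, $$
where $a_u \otimes y_u = G(u,0) - G(u-1,0)$. Since the $a_u$ are independent, every $y_u$ vanishes. Thus all the squares in the row from $(0,0)$ to $(m_2,0)$ are null. As $(m_2,m_1)$ is null, the same argument applies to the column from $(m_2,0)$ to $(m_2,m_1)$. The translates of this row and column by powers of $\mu$ form a bi-infinite monotone staircase of null squares.

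Every vertex of the grid is the end of an arc. Hence, by Lemma \ref{lemma:corner}, a monotone path of null squares remains null when one of its corners is pushed across a vertex. Any two monotone paths with the same endpoints are related by a sequence of such moves. Since every square of the plane lies on a monotone path with both endpoints on the staircase, every square is null.
\end{proof}

\begin{remark}\label{rem:essential}
Some form of boundary incompressibility is necessary in Lemma \ref{lemma:cover}\eqref{i:distinct}, and in the theorems: a boundary parallel annulus has complexity $0$ and can have any slope.

For spanning surfaces in $S^3$, there is a different route to $\delta \leq 2$. With suitable sign conventions, the Gordon--Litherland formula \cite{gl} gives $\abs{s(F)/2 + \operatorname{sign}(K)} \leq 1 + x(F)$, and one adds the inequalities for $F_1$ and $F_2$. This inequality fails for essential surfaces with several sheets. For instance, the torus knot $T(3,7)$ has signature $-8$, while its cabling annulus has slope $21$ and complexity $0$.
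\end{remark}

We can now assemble the two halves of the count. Let $n = d/\abs{Q}$ be the degree of $M' \to M_Q$. At most $n$ regions of $M'$ lie over a given region of $M_Q$. Thus, requiring one square of $M_Q$ to be null imposes at most $m_1 m_2 \, n$ linear conditions on $\calP$.

\begin{proof}[Proof of Theorem \ref{thm:order}]
On each of the $\abs{Q}/k_Q$ boundary tori of $M_Q$, choose coordinates and require the squares $(0,0)$ and $(m_2,0)$ to be null. This imposes at most
$$ 2 \, m_1 m_2 \, n \cdot \frac{\abs{Q}}{k_Q} = \frac{2 \, m_1 m_2 \, d}{k_Q} $$
linear conditions. By Lemma \ref{lemma:torus}, a potential satisfying these conditions vanishes on every region that meets $\bdy M'$. By Lemma \ref{lemma:many}, it is zero. Therefore,
$$ m_1 m_2 \, d \, (\delta - \varepsilon) \leq \dim \calP \leq \frac{2 \, m_1 m_2 \, d}{k_Q}. $$
Since $\varepsilon$ is arbitrary, $\delta \leq 2/k_Q$. Finally, $\pi_1(Y)$ is residually finite. Thus we may choose $Q$ so that $k_Q = k$ when $k$ is finite, and so that $k_Q$ is arbitrarily large when $k$ is infinite.
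\end{proof}

\begin{remark}\label{rem:sharp}
We have seen that equality holds in Theorem \ref{thm:order} for the checkerboard surfaces of a reduced alternating diagram, and for the core of a Heegaard solid torus in a lens space. The latter examples realize every finite $k$.

There are also examples with $k > 1$ and incompressible boundary. Let $M$ be the exterior of the torus knot $T(2,r)$, for odd $r \geq 3$. Let $F_1$ be the fiber, let $F_2$ be the cabling annulus, and let $\mu$ be the slope $2r \pm 1$ in the standard framing. Then $Y$ is a lens space whose fundamental group is generated by $K$, so $k = 2r \pm 1$. We have $m_1 = k$, $m_2 = 2$, $i = 2r$ and $\chi(F_1) = 2 - r$. Equation \eqref{eq:delta} gives $2k \delta = 4$. These examples attain equality in Theorem \ref{thm:finite} as well.
\end{remark}

To prove Theorem \ref{thm:finite}, we need to pass from one boundary torus of $M_Q$ to the next.

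\begin{lemma}\label{lemma:connected}
Suppose that $\pi_1(R)$ has trivial image in $\pi_1(M)$, for every region $R$ that meets $\bdy M$. Then, in every connected cover of $M$, the union of the boundary and the arcs of intersection is connected.
\end{lemma}

\begin{proof}
Every face is $\pi_1$--injective in $M$, because the circles of $F_1 \cap F_2$ are essential. A face that meets $\bdy M$ lies in the boundary of a region that meets $\bdy M$, so it must be a disk. In particular, such a face is not adjacent to a circle of $F_1 \cap F_2$. Every face adjacent to an arc meets $\bdy M$, and so does every component of $F_j$. It follows that all faces are disks meeting $\bdy M$. Hence every region meets $\bdy M$, and lifts to a compact region of $\Mt$.

Let $Z \subset \Mt$ be the preimage of $\bdy M \cup F_1 \cup F_2$. Every component of $Z$ contains a boundary plane, so it is not contained in any compact set. Suppose that some region of $\Mt$ has disconnected boundary. Pushing one boundary component into that region gives a closed surface disjoint from $Z$. As $\Mt$ is contractible, this surface separates $\Mt$, and one side is compact. But both sides meet $Z$, so the compact side contains a component of $Z$. This is a contradiction.

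Thus every region of $\Mt$ has connected boundary, which implies that $Z$ is connected. Since the faces are disks, deleting their interiors leaves $Z$ connected. This proves the lemma for $\Mt$, hence for every connected cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By hypothesis $\delta > 0$, so Theorem \ref{thm:order} implies that $k$ is finite. We consider only those quotients $Q$ for which $k_Q = k$.

Suppose first that some region $R$ meeting $\bdy M$ has non-trivial image in $\pi_1(M)$. On each boundary torus of $M_Q$, choose coordinates so that the square $(0,0)$ lies over $R$. By Lemma \ref{lemma:cover}\eqref{i:region}, a total of $m_1 m_2 \, \varepsilon d$ conditions makes all of these squares null. A further $m_1 m_2 \, d/k$ conditions make all the squares $(m_2,0)$ null. As in the proof of Theorem \ref{thm:order}, these conditions force the potential to vanish. Thus $\delta - \varepsilon \leq \varepsilon + 1/k$ for every $\varepsilon > 0$, contradicting our hypothesis.

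Therefore, Lemma \ref{lemma:connected} applies. We may order the boundary tori of $M_Q$ so that each one after the first is joined to an earlier one by an arc of intersection. By Lemma \ref{lemma:torus}, imposing $2 \, m_1 m_2 \, n$ conditions makes every square of the first torus null.

Let $T$ be a later torus, and suppose we have passed to a subspace of $\calP$ on which all the earlier tori are null. The four quadrants around an arc from $T$ to an earlier torus are null. We may therefore choose coordinates on $T$ so that $(0,0)$, $(1,0)$ and $(0,-1)$ are null. Translating by $\mu$, we see that $(m_2, m_1 - 1)$ is null as well. Now, in any lift of the plane, walk to $(m_2,0)$ along a row from $(1,0)$, and along a column from $(m_2, m_1 - 1)$. By \eqref{eq:jumps},
$$ G(m_2, 0) \in \Span(a_2, \ldots, a_{m_2}) \otimes \Span(b_1, \ldots, b_{m_1 - 1}). $$
This space has dimension $(m_1 - 1)(m_2 - 1) = \theta \, m_1 m_2$. The square $(m_2,0)$ of $T$ has $n$ lifts to $M'$, so $\theta \, m_1 m_2 \, n$ further conditions make it null. By Lemma \ref{lemma:torus}, all of $T$ is then null.

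After treating every torus in this way, we conclude from Lemma \ref{lemma:many} that
$$ m_1 m_2 \, d \, (\delta - \varepsilon) \leq 2 \, m_1 m_2 \, n + \Big( \frac{\abs{Q}}{k} - 1 \Big) \, \theta \, m_1 m_2 \, n. $$
Dividing by $m_1 m_2 \, d = m_1 m_2 \, n \abs{Q}$ and letting $\varepsilon \to 0$, we obtain
$$ \delta \leq \frac{\theta}{k} + \frac{2 - \theta}{\abs{Q}}. $$
Since $\theta < 1$ and $\delta > 1/k$, this bounds $\abs{Q}$. If $\pi_1(Y)$ were infinite, residual finiteness would provide arbitrarily large quotients $Q$ with $k_Q = k$. Hence $\pi_1(Y)$ is finite, and taking $Q = \pi_1(Y)$ gives the stated inequality.

Finally, if $\pi_1(Y)$ is non-trivial, this inequality gives $\delta \leq \theta + (2 - \theta)/2 < 3/2$. Thus $\delta \geq 3/2$ implies that $Y$ is simply connected, hence $Y \cong S^3$ by Perelman's theorem; see \cite{afw}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agol}
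I.~Agol, \emph{Bounds on exceptional Dehn filling}, Geom. Topol. \textbf{4} (2000), 431--449.

\bibitem{afw}
M.~Aschenbrenner, S.~Friedl, and H.~Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, European Mathematical Society, 2015.

\bibitem{cgls}
M.~Culler, C.~McA. Gordon, J.~Luecke, and P.~B. Shalen, \emph{Dehn surgery on knots}, Ann. of Math. (2) \textbf{125} (1987), 237--300.

\bibitem{friedman}
J.~Friedman, \emph{Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture}, Mem. Amer. Math. Soc. \textbf{233} (2015), no.~1100.

\bibitem{futer}
D.~Futer, \emph{Fiber detection for state surfaces}, Algebr. Geom. Topol. \textbf{13} (2013), 2799--2807.

\bibitem{fkp:slopes}
D.~Futer, E.~Kalfagianni, and J.~S. Purcell, \emph{Slopes and colored Jones polynomials of adequate knots}, Proc. Amer. Math. Soc. \textbf{139} (2011), 1889--1896.

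\bibitem{garoufalidis}
S.~Garoufalidis, \emph{The Jones slopes of a knot}, Quantum Topol. \textbf{2} (2011), 43--69.

\bibitem{gl}
C.~McA. Gordon and R.~A. Litherland, \emph{On the signature of a link}, Invent. Math. \textbf{47} (1978), 53--69.

\bibitem{greene}
J.~E. Greene, \emph{Alternating links and definite surfaces}, Duke Math. J. \textbf{166} (2017), 2133--2151.

\bibitem{guirardel}
V.~Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 847--888.

\bibitem{hempel}
J.~Hempel, \emph{Residual finiteness for $3$-manifolds}, Combinatorial group theory and topology, Ann. of Math. Stud., vol. 111, Princeton Univ. Press, 1987, pp.~379--396.

\bibitem{howie}
J.~Howie, \emph{A characterisation of alternating knot exteriors}, Geom. Topol. \textbf{21} (2017), 2353--2371.

\bibitem{ichihara}
K.~Ichihara, \emph{Degeneracy slopes, boundary slopes and exceptional surgery slopes}, arXiv:2507.20734.

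\bibitem{im}
K.~Ichihara and S.~Mizushima, \emph{Bounds on numerical boundary slopes for Montesinos knots}, Hiroshima Math. J. \textbf{37} (2007), 211--252.

\bibitem{kalfagianni}
E.~Kalfagianni, \emph{Remarks on Jones slopes and surfaces of knots}, Acta Math. Vietnam. \textbf{46} (2021), 289--299.

\bibitem{kt}
E.~Kalfagianni and A.~T. Tran, \emph{Knot cabling and the degree of the colored Jones polynomial}, New York J. Math. \textbf{21} (2015), 905--941.

\bibitem{lottluck}
J.~Lott and W.~L\"uck, \emph{$L^2$-topological invariants of $3$-manifolds}, Invent. Math. \textbf{120} (1995), 15--60.

\bibitem{luck}
W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{ozawa}
M.~Ozawa, \emph{Essential state surfaces for knots and links}, J. Aust. Math. Soc. \textbf{91} (2011), 391--404.

\bibitem{pw}
P.~Przytycki and D.~T. Wise, \emph{Separability of embedded surfaces in 3-manifolds}, Compos. Math. \textbf{150} (2014), 1623--1630.

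\bibitem{torisu}
I.~Torisu, \emph{Boundary slopes for knots}, Osaka J. Math. \textbf{33} (1996), 47--55.

\bibitem{whiteley}
W.~Whiteley, \emph{Some matroids from discrete applied geometry}, Matroid theory, Contemp. Math., vol. 197, Amer. Math. Soc., 1996, pp.~171--311.

\end{thebibliography}

\end{document}
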